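\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Leh{\mathfrak{L}}
\def\Qeh{\mathcal{Q}}
\def\Meh{\mathcal{M}}
\def\kk{\mathbf{k}}
\def\vphi{\varphi}
\def\ep{\varepsilon}

\title[Optimal partitions of balls and spheres]{Conical minimizers and reduction of dimension for optimal partitions of balls and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the partitions of the unit ball of $\R^N$ into $m$ disjoint open sets which minimize
$$
\max_{1\le i\le m}\lambda_1(\omega_i),
$$
where $\lambda_1$ is the first Dirichlet eigenvalue. For $3\le m\le N+1$ we prove that every minimal partition consists of cones which depend on $m-1$ variables only, and that the same problem on $S^{N-1}$ reduces to $S^{m-2}$. In particular, in every dimension the only minimal $3$-partition of the ball is given by three wedges of angle $2\pi/3$. For eigenvalues of arbitrary orders $k_1,\dots,k_m$, we obtain a similar reduction of the optimal values when $N\ge\sum_i k_i(k_i+1)/2$.
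\end{abstract}

\maketitle

\section{Introduction}

Let $B^N$ be the open unit ball of $\R^N$, $N\ge2$, let $S^{N-1}$ be its boundary, and let $m\ge2$. For $X=B^N$ or $X=S^{N-1}$ we consider the optimal partition problem
\begin{equation}\label{eq:L}
\Leh_m(X)=\inf_{\substack{\emptyset\ne\omega_i\subset X\text{ open}\\ \omega_i\cap\omega_j=\emptyset\ \forall i\ne j}}\ \max_{1\le i\le m}\lambda_1(\omega_i).
\end{equation}
A family which attains the infimum is called a \emph{minimal partition}. We define the exponent $\alpha_m(N)>0$ by
$$
\Leh_m(S^{N-1})=\alpha_m(N)\,\big(\alpha_m(N)+N-2\big),
$$
and we denote by $j_\nu$ the first positive zero of the Bessel function $J_\nu$. Every partition of the sphere generates a partition of the ball into cones, and every partition of $S^{N-1}$ can be suspended to $S^N$. The questions we address are whether the first construction is optimal, and whether anything is gained over the second one by using the additional dimension.

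Our first result answers both questions when $m\le N+1$.

\begin{thm}\label{thm:main1}
Let $m\ge3$ and $N\ge m-1$. Put $\alpha=\alpha_m(m-1)$ and $\nu=\alpha+N/2-1$.
\begin{itemize}
\item[$(i)$] We have $\alpha_m(N)=\alpha$ and $\Leh_m(B^N)=j_\nu^2$.
\item[$(ii)$] Let $(\omega_1,\dots,\omega_m)$ be a minimal partition of $B^N$. Then each $\omega_i$ is connected and, after a rotation, the first eigenfunctions have the form
$$
u_i(x)=|x|^{-\nu}J_\nu(j_\nu|x|)\,U_i(x_1,\dots,x_{m-1}),
$$
with $U_i$ positively homogeneous of degree $\alpha$. Thus, up to null sets, $\omega_i=B^N\cap(C_i\times\R^{N-m+1})$ for a cone $C_i\subset\R^{m-1}$.
\item[$(iii)$] For every $N\ge2$ we have $\Leh_3(B^N)=j^2_{(N+1)/2}$. Up to rotations and null sets, the only minimal $3$-partition consists of three wedges of angle $2\pi/3$.
\end{itemize}
\end{thm}

Some restriction on $m$ is necessary. For fixed $N$ the value $\Leh_m(B^N)$ grows like $m^{2/N}$, whereas the best partition into cones has energy of order $m^{2/(N-1)}$.

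Problem \eqref{eq:L} describes the strong competition limit of $m$ densities. Existence and regularity of minimizers were studied by Conti, Terracini and Verzini \cite{CTV} and by Helffer, Hoffmann-Ostenhof and Terracini \cite{HHOT1}. Few minimizers are known explicitly, apart from the nodal partitions of Courant-sharp eigenfunctions, and in a ball of dimension $N\ge3$ these occur only for $m\le2$ \cite{HPS}. For the disk, the optimality of three equal sectors is the ``Mercedes star'' conjecture; Helffer and Hoffmann-Ostenhof \cite{HHO} proved it under the assumption that the centre lies on the boundary of the partition. We recall that a proof of this planar case, by a radial transplantation to the sphere, was recently announced by M.~Persson Sundqvist. We have not been able to consult or verify that reference, and we claim no priority for the case $N=2$, $m=3$, or for the idea of such a transplantation.

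On spheres, $\alpha_3(3)=3/2$ was proved in \cite{HHOT2}. Soave and Terracini \cite{ST} extended this to all dimensions, and showed that $\alpha_m(N)$ bounds from below the growth of entire solutions of competition systems with $m$ components. For $m\ge4$, to our knowledge, it was not known whether $\alpha_m(N)$ eventually stops decreasing, nor whether minimal partitions of balls of dimension $N\ge3$ are conical. Theorem \ref{thm:main1} shows, for instance, that the $4$-partition problem on every ball and every sphere in $\R^N$, $N\ge3$, reduces to the one on $S^2$.

Next we turn to eigenvalues of higher order, for which optimal partitions were studied in \cite{TT,RTT}. Given $\kk=(k_1,\dots,k_m)$, define $\Leh_\kk(X)$ and $\alpha_\kk(N)$ as before, with $\lambda_{k_i}(\omega_i)$ in place of $\lambda_1(\omega_i)$. Let $\gamma_N$ be the standard Gaussian measure on $\R^N$. We write $\Leh_\kk(\gamma_N)$ for the same infimum over partitions of $\R^N$, the eigenvalues being those of the quotient $\int|\nabla u|^2d\gamma_N/\int u^2d\gamma_N$ with Dirichlet conditions.

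\begin{thm}\label{thm:main2}
Let $m\ge2$, and suppose that $K:=\sum_{i=1}^m k_i(k_i+1)/2\ge3$. Put $\alpha=\Leh_\kk(\gamma_{K-1})$. Then, for every $N\ge K$,
$$
\alpha_\kk(N)=\Leh_\kk(\gamma_N)=\alpha\qquad\text{and}\qquad \Leh_\kk(B^N)=j^2_{\alpha+N/2-1}.
$$
In particular, the infimum in the ball does not change if only partitions into cones are allowed.
\end{thm}

In the paper of Tavares and Terracini \cite{TT}, a partition is replaced by the product of the unit spheres of the eigenspaces of its cells, and a Borsuk--Ulam theorem is used to impose odd conditions on all the components at the same time. We also impose conditions on all the components at once, but we let the antipodal map act on a sphere of directions of the ambient space. We look for one half-space, or one linear tilt of the measure, which leaves the energy balanced on the whole product. The number of conditions does not depend on $N$. Hence in high dimension a good direction exists, and we show that it can be removed.

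Several ideas are borrowed. Repeated bisection is the localization method of \cite{PW,GM}; see \cite{FG} for the case of several constraints. We combine it with Caffarelli's contraction theorem \cite{Caf}, whose spectral consequences were pointed out by Milman \cite{Mil}. A reduction to $m-1$ variables is known for Gaussian clusters of least perimeter \cite{MN}. Lemma \ref{lem:uc} below is a version of Almgren's frequency argument.

The paper is organized as follows. In Section \ref{sec:2} we construct maps into the sphere which preserve disjoint supports and lower the energy. Section \ref{sec:3} contains the proof of Theorem \ref{thm:main1}. In Section \ref{sec:4} we prove Theorem \ref{thm:main2} and indicate what remains open.

\section{Transplantation for general radial problems}\label{sec:2}

Throughout this section $N\ge2$, $\alpha>0$, and
$$
\nu=\alpha+\frac N2-1,\qquad \mu=\alpha(\alpha+N-2).
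$$
For a positive function $\varrho$ on an interval $J$, and $f=f(s,\theta)$, put
$$
\Qeh_\varrho(f)=\int_J\int_{S^{N-1}}\big(f_s^2+|\nabla_\theta f|^2-\mu f^2\big)\,\varrho(s)\,d\theta\,ds.
$$
On $S^N\subset\R^{N+1}$ we use the quadratic forms
\begin{align*}
q_\alpha(u)&=\int_{S^N}\big(|\nabla u|^2-\alpha(\alpha+N-1)u^2\big),\\
\ell_p(u)&=\int_{S^N}(p\cdot x)\big(|\nabla u|^2-\alpha(\alpha+N)u^2\big),\qquad p\in\R^{N+1}.
\end{align*}
Observe that $\ell_p$ is linear in $p$.

\subsection{The radial profile. A comparison lemma}

We consider three settings. Each consists of a space $X$, coordinates $(s,\theta)\in J\times S^{N-1}$, a form $q$, a profile $\vphi$ and a density $\varrho$.

\begin{itemize}
\item[(B)] $X=B^N$, $x=e^s\theta$, $J=(-\infty,0)$, $q(u)=\int(|\nabla u|^2-j_\nu^2u^2)\,dx$, and
$$\vphi=|x|^{1-N/2}J_\nu(j_\nu|x|),\qquad \varrho=J_\nu(j_\nu e^s)^2.$$
\item[(G)] $X=\R^N$, $x=e^s\theta$, $J=\R$, $q(u)=\int(|\nabla u|^2-\alpha u^2)\,d\gamma_N$, and
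$$\vphi=|x|^\alpha,\qquad \varrho=(2\pi)^{-N/2}\exp(2\nu s-e^{2s}/2).$$
\item[(S)] $X=S^N$, with a pole $p\in S^N$ and a parameter $t\in[0,1)$. Here $x=\theta/\cosh s+p\tanh s$ with $\theta\perp p$, $J=\R$, $q=q_\alpha+t\ell_p$, and
$$\vphi=(\cosh s)^{-\alpha},\qquad \varrho=(1+t\tanh s)\varrho_0,\qquad \varrho_0:=(\cosh s)^{-2\nu}.$$
\end{itemize}

Let $X^*$ be $X$ with the origin, or the points $\pm p$, removed. Since $N\ge2$, points have zero capacity, and $C_c^\infty(\omega\cap X^*)$ is dense in $H^1_0(\omega)$ for every open $\omega\subset X$. In case (G), Sobolev spaces are taken with respect to $\gamma_N$.

\begin{lemma}\label{lem:rep}
In each setting, $q(\vphi f)=\Qeh_\varrho(f)$ whenever $f\in H^1(J\times S^{N-1})$ has compact support. The same holds when $f\in H^1(S^{N-1})$ is independent of $s$.
\end{lemma}

\begin{proof}
The metric is $a^2(ds^2+d\theta^2)$, where $a=|x|$ in (B) and (G), and $a=1/\cosh s$ in (S). The profile satisfies, respectively,
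\begin{gather*}
-\Delta\vphi+\mu a^{-2}\vphi=j_\nu^2\vphi,\qquad -\Delta\vphi+x\cdot\nabla\vphi+\mu a^{-2}\vphi=\alpha\vphi,\\
-\Delta\vphi+\mu a^{-2}\vphi=\alpha(\alpha+N-1)\vphi.
\end{gather*}
In case (S) we also have $\nabla(p\cdot x)\cdot\nabla\vphi=-\alpha(p\cdot x)\vphi$. Let $h$ be, respectively, $1$, the density of $\gamma_N$, and $1+t\,p\cdot x$. Then $\varrho=h\vphi^2a^{N-2}$, and the claim follows from
$$
\int h|\nabla(\vphi f)|^2=\int h\vphi^2|\nabla f|^2-\int\vphi f^2\operatorname{div}(h\nabla\vphi).
$$
If $f$ is independent of $s$, the boundary terms are multiples of $\varrho\,\vphi_s/\vphi$, which tends to zero at both ends of $J$.
\end{proof}

Let $c=\int_J\varrho/\int_\R\varrho_0$, and let $\Phi:J\to\R$ be the increasing diffeomorphism such that
\begin{equation}\label{eq:Phi}
c\,\varrho_0(\Phi(s))\,\Phi'(s)=\varrho(s).
\end{equation}

\begin{lemma}\label{lem:expand}
In cases {\rm(B)} and {\rm(G)}, and in case {\rm(S)} with $t>0$, we have $\Phi'>1$ on $J$.
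\end{lemma}

\begin{proof}
1. Write $\varrho=Y^{-2\nu}$. We claim that $Y''>Y$, that $Y'/Y\to-1$ at the left end of $J$, and that $Y'/Y$ has a limit in $[1,+\infty]$ at the right end.

In cases (B) and (G) put $Y'/Y=-1+z/\nu$, so that
$$
\frac{Y''}{Y}=1+\frac{z'-2z}{\nu}+\frac{z^2}{\nu^2}.
$$
In (G) we have $z=e^{2s}/2$. In (B), the product formula for $J_\nu$ gives
$$
z=\sum_{l\ge1}\frac{2y^2}{j_{\nu,l}^2-y^2},\qquad y=j_\nu e^s,
$$
where $j_{\nu,l}$ are the positive zeros of $J_\nu$. Each term $\zeta$ of this sum satisfies $\zeta'=2\zeta+\zeta^2$. In both cases $z'\ge2z>0$, and $z$ increases from $0$ to $+\infty$.

In case (S) write $t=\tanh\tau$ and $\kappa=1/(2\nu)$. Then $Y$ is a multiple of $(\cosh s)^{1+\kappa}(\cosh(s+\tau))^{-\kappa}$. Hence $Y'/Y\to\pm1$ as $s\to\pm\infty$, and
$$
\frac{Y''}{Y}=1+\kappa(1+\kappa)\big(\tanh(s+\tau)-\tanh s\big)^2>1.
$$
The claim is proved.

2. As $\sigma\to-\infty$ we have $\varrho_0(\sigma)\sim2\nu\int_{-\infty}^\sigma\varrho_0$. By \eqref{eq:Phi} and l'H\^opital's rule,
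$$
\lim_{s\to-\infty}\Phi'=\lim_{s\to-\infty}\frac{\varrho(s)}{2\nu\int_{-\infty}^s\varrho}=-\lim_{s\to-\infty}\frac{Y'}{Y}=1.
$$
Since $\varrho$ tends to zero at the right end of $J$, the same argument shows that there $\lim\Phi'=\lim Y'/Y\ge1$. Therefore, if $\Phi'\le1$ somewhere, then $\Phi'$ attains a minimum value, not larger than $1$, at a point of $J$. Now
$$
\log\Phi'=2\nu\log\cosh\Phi-2\nu\log Y-\log c.
$$
At the minimum point $\Phi''=0$, so that $Y'/Y=\Phi'\tanh\Phi$, and
$$
0\le(\log\Phi')''=2\nu\Big((\Phi')^2-\frac{Y''}{Y}\Big)<0.
$$
This is a contradiction.
\end{proof}

\subsection{Transplantation to the sphere}

Use the coordinates of (S) on the target $S^N$, with an arbitrary pole in cases (B) and (G) and with the same pole in case (S). Let $\Psi:X^*\to S^N\setminus\{\pm p\}$ be the diffeomorphism $(s,\theta)\mapsto(\Phi(s),\theta)$. For $u=\vphi f$ define
$$
Tu(\sigma,\theta)=\sqrt c\,(\cosh\sigma)^{-\alpha}f(\Phi^{-1}(\sigma),\theta).
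$$
The map $T$ is linear and injective, and it preserves disjointness of supports.

\begin{prop}\label{prop:T}
In the cases of Lemma \ref{lem:expand}, $T$ maps $H^1_0(\omega)$ into $H^1_0(\Psi(\omega\cap X^*))$ for every open $\omega\subset X$. Moreover
$$
q_\alpha(Tu)\le q(u),
$$
and the inequality is strict unless $u/\vphi$ is independent of $s$.
\end{prop}

\begin{proof}
Let $u\in C_c^\infty(X^*)$. We apply Lemma \ref{lem:rep} on $X$, and on $S^N$ with $t=0$, and change variables by \eqref{eq:Phi}. This gives
\begin{equation}\label{eq:defect}
q_\alpha(Tu)=q(u)-\int_J\int_{S^{N-1}}\big(1-(\Phi')^{-2}\big)f_s^2\,\varrho\,d\theta\,ds.
\end{equation}
Since $\Phi'>1$, we have $\cosh\Phi(s)\ge C^{-1}\cosh s$. Hence
$$
\|Tu\|_{L^2}^2=\int_J\int_{S^{N-1}}\frac{f^2\varrho}{\cosh^2\Phi}\,d\theta\,ds\le C\|u\|^2_{L^2}.
$$
Together with \eqref{eq:defect}, this shows that $\|Tu\|_{H^1}^2$ and the integral in \eqref{eq:defect} are both bounded by $C\|u\|_{H^1}^2$. By density, \eqref{eq:defect} holds on $H^1_0(X)$ and the statement about $H^1_0(\omega)$ follows. The last assertion follows from \eqref{eq:defect} and Lemma \ref{lem:expand}.
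\end{proof}

\subsection{Comparison of the optimal levels}

\begin{prop}\label{prop:levels}
For every $\kk$ and every $N\ge2$,
\begin{gather}
\alpha_\kk(N+1)\le\Leh_\kk(\gamma_N)\le\alpha_\kk(N),\label{eq:chainG}\\
j^2_{\alpha_\kk(N+1)+N/2-1}\le\Leh_\kk(B^N)\le j^2_{\alpha_\kk(N)+N/2-1}.\label{eq:chainB}
\end{gather}
The upper bounds are obtained with partitions into cones.
\end{prop}

\begin{proof}
Let $\alpha>\alpha_\kk(N)$. There are disjoint open sets $\omega_i\subset S^{N-1}$ and $k_i$-dimensional spaces $E_i\subset C_c^\infty(\omega_i)$ on which $\int(|\nabla f|^2-\mu f^2)\le0$. In cases (B) and (G), the space $\vphi E_i$ is contained in $H^1_0$ of the cone over $\omega_i$, and $q\le0$ on it by Lemma \ref{lem:rep}. Since $j_\nu$ is continuous and increasing in $\nu$, the upper bounds follow.

Conversely, let $\alpha>0$ be such that $\Leh_\kk(\gamma_N)<\alpha$, or such that $\Leh_\kk(B^N)<j_\nu^2$. There are disjoint open sets $\omega_i\subset X$ and $k_i$-dimensional spaces $E_i\subset H^1_0(\omega_i)$ on which $q\le0$. By Proposition \ref{prop:T}, $q_\alpha\le0$ on $TE_i$. Hence $\alpha_\kk(N+1)\le\alpha$, which gives the lower bounds.
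\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:3}

By Proposition \ref{prop:levels}, the value of the problem in the ball is determined as soon as $\alpha_m(N)=\alpha_m(N+1)$. To prove this equality we apply Proposition \ref{prop:T} in case (S), with a pole which is suitable for all the components at once.

It is convenient to work with functions. Let
$$
\Meh(S^N)=\big\{u\in H^1(S^N;\R^m):\ \|u_i\|_{L^2}=1,\ u_iu_j=0\text{ a.e. for }i\ne j\big\},
$$
and put $R_i(u)=\|\nabla u_i\|^2_{L^2}$.

\begin{lemma}\label{lem:functions}
For $N\ge1$ we have $\Leh_m(S^N)=\inf_{\Meh(S^N)}\max_iR_i$.
\end{lemma}

\begin{proof}
The first eigenfunctions of a partition form an element of $\Meh(S^N)$. Conversely, let $u\in\Meh(S^N)$, and approximate $|u_i|$ in $H^1$ by Lipschitz functions $w_i\ge0$. The functions $v_i=(w_i-\sum_{j\ne i}w_j)^+$ converge to $|u_i|$ in $H^1$. The sets $\{v_i>0\}$ are open and disjoint, and $v_i\in H^1_0(\{v_i>0\})$.
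\end{proof}

Let $v\in H^1(S^N)$ be nonconstant, and define $\alpha>0$ by $q_\alpha(v)=0$. We say that $v$ is \emph{invariant along} $p\in S^N$ if, in the coordinates of (S), $(\cosh s)^\alpha v$ is independent of $s$. Equivalently, the extension of $v$ to $\R^{N+1}$ which is homogeneous of degree $\alpha$ is invariant under translations in the direction $p$. In this case $\{v\ne0\}$ is, up to a null set, a union of meridians joining $-p$ to $p$.

\begin{prop}\label{prop:value}
If $m\ge3$ and $N\ge m-1$, then $\alpha_m(N)=\alpha_m(N+1)$.
\end{prop}

\begin{proof}
1. For $l=1,\dots,m$, the sum of the $l$ largest among $R_1,\dots,R_m$ is weakly lower semicontinuous, and its sublevel sets in $\Meh(S^N)$ are weakly compact. We minimize these $m$ sums one after the other. This gives $u\in\Meh(S^N)$ for which the decreasing rearrangement of $(R_1,\dots,R_m)$ is minimal in the lexicographic order. No $u_i$ is constant, and we write $R_i(u)=\alpha_i(\alpha_i+N-1)$ with $\alpha_i>0$. By Lemma \ref{lem:functions}, $\max_i\alpha_i=\alpha_m(N+1)$.

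Split $\{1,\dots,m\}$ into classes $I_1,\dots,I_r$ on which $\alpha_i$ is constant, ordered by decreasing value. Put $V_0=\R^{N+1}$ and
$$
V_l=\{p\in V_{l-1}:\ \ell_p(u_i)=\ell_p(u_j)\text{ for all }i,j\in I_l\},
$$
where $\ell_p$ is formed with the exponent of the class $I_l$. Each $V_l$ is a linear subspace, and
$$
\dim V_r\ge N+1-\sum_{l=1}^r(|I_l|-1)\ge N+2-m\ge1.
$$

2. Fix a unit vector $p\in V_r$. We prove by induction on $l$ that $u_i$ is invariant along $p$ for all $i\in I_l$. Assume this for the earlier classes, and let $\alpha$ be the exponent of $I_l$. Replacing $p$ by $-p$ if necessary, we have $\ell_p(u_i)\le0$ for all $i\in I_l$. Choose $t>0$ so small that $q_\alpha(u_j)+t\ell_p(u_j)<0$ for all $j$ in the later classes. Let $T$ be the operator of case (S) with these $\alpha$, $p$ and $t$.

Keep the components of the earlier classes, and replace each of the other components $u_j$ by $Tu_j/\|Tu_j\|_{L^2}$. The map $\Psi$ preserves every meridian, hence also the supports of the components that we kept. So the new vector belongs to $\Meh(S^N)$. By Proposition \ref{prop:T}, its components in the later classes satisfy $q_\alpha<0$, while
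$$
q_\alpha(Tu_i)\le t\ell_p(u_i)\le0\qquad\text{for }i\in I_l.
$$
If some $u_i$ with $i\in I_l$ is not invariant along $p$, the first inequality is strict for this $i$. The new vector is then lexicographically smaller than $u$, a contradiction.

3. Thus $u_i=(\cosh s)^{-\alpha_i}f_i(\theta)$ for every $i$. The functions $f_i\in H^1(S^{N-1})$ have disjoint supports, and Lemma \ref{lem:rep} gives
$$
\int_{S^{N-1}}|\nabla f_i|^2=\alpha_i(\alpha_i+N-2)\int_{S^{N-1}}f_i^2.
$$
By Lemma \ref{lem:functions}, $\alpha_m(N)\le\alpha_m(N+1)$. The opposite inequality is contained in \eqref{eq:chainG}.
\end{proof}

In order to describe all the minimizers we need the following property. It is classical for planar domains \cite{HHOT1}, and we include a proof for spheres.

\begin{lemma}\label{lem:uc}
Let $(\omega_1,\dots,\omega_m)$ be a minimal partition of $S^N$, $N\ge2$. Then each $\omega_i$ is connected and $\lambda_1(\omega_i)=\Leh_m(S^N)$.
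\end{lemma}

\begin{proof}
Let $\alpha=\alpha_m(N+1)$, and let $I$ be the set of indices such that $\lambda_1(\omega_i)=\Leh_m(S^N)$. For every $i$ choose a first eigenfunction $u_i$ of $\omega_i$ which is supported in one connected component. If the statement is false, then all the $u_i$ with $i\in I$ vanish on some nonempty open set. Choose $p$ so that $-p$ belongs to this set. Write $u_i=(\cosh s)^{-\alpha}f_i$, and define the following functions of $s$ by integration over $S^{N-1}$:
$$
M_i=\int f_i^2,\qquad A_i=\int(\partial_sf_i)^2,\qquad B_i=\int\big(|\nabla_\theta f_i|^2-\mu f_i^2\big).
$$

1. Let $\xi\in C_c^\infty(\R)$, and transport the sets $\omega_i$ and the functions $f_i$ by the map $s\mapsto s+\ep\xi(s)$. By Lemma \ref{lem:rep} and density, $q_\alpha(u_i)$ changes by $\ep\,\delta_i(\xi)+O(\ep^2)$, where
$$
\delta_i(\xi)=\int_\R\big[\varrho_0'\xi\,(A_i+B_i)+\varrho_0\xi'\,(B_i-A_i)\big]\,ds.
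$$
For $i\notin I$ the inequality $q_\alpha(u_i)<0$ persists when $\ep$ is small. Hence, by minimality, the linear space $\{(\delta_i(\xi))_{i\in I}\}\subset\R^I$ does not meet the open negative orthant. So there are $c_i\ge0$, $i\in I$, not all zero, such that $\sum c_i\delta_i(\xi)=0$ for every $\xi$.

Put $M=\sum c_iM_i$, $A=\sum c_iA_i$ and $P=\sum c_i(B_i-A_i)$. The last identity says that $\varrho_0P'=2\varrho_0'A$. Testing the equation of $u_i$ with $\xi u_i$ gives a second identity, and the Cauchy--Schwarz inequality bounds $M'$. Altogether, with $G=\varrho_0M'$,
\begin{equation}\label{eq:almgren}
|P'|\le4\nu A,\qquad G'=2\varrho_0(2A+P),\qquad (M')^2\le4MA.
\end{equation}
In particular $P$ and $G$ are locally absolutely continuous.

2. Let $s_0$ be the largest number such that $M=0$ on $(-\infty,s_0]$. It is finite, by the choice of $p$ and because $M\not\equiv0$. The functions $A$, $P$ and $G$ vanish on $(-\infty,s_0)$. Put $a(s)=\int_{s_0}^sA$. This is positive for $s>s_0$, since otherwise $M$ would vanish beyond $s_0$.

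By \eqref{eq:almgren} we have $|P|\le4\nu a$. Integrating the equation for $G$, we deduce that $G\ge C^{-1}a$ on some interval $(s_0,s_0+\delta)$. On this interval $G>0$, $M>0$ and $|P|\le CG$. Therefore
$$
G'\ge\varrho_0\frac{(M')^2}{M}-CG=G\Big(\frac{M'}{M}-C\Big).
$$
Thus $e^{Cs}G/M$ is nondecreasing, and $M'/M$ stays bounded as $s\downarrow s_0$. This contradicts $M(s_0)=0$.
\end{proof}

\begin{prop}\label{prop:structure}
Let $(\omega_1,\dots,\omega_m)$ be a minimal partition of $S^N$, $N\ge2$, with first eigenfunctions $u_i$. There is a subspace $V\subset\R^{N+1}$, of codimension at most $m-1$, such that every $u_i$ is invariant along every unit vector of $V$.
\end{prop}

\begin{proof}
Let $\alpha=\alpha_m(N+1)$. By Lemma \ref{lem:uc}, $q_\alpha(u_i)=0$ for all $i$. Put
$$
V=\{p:\ \ell_p(u_1)=\dots=\ell_p(u_m)\},
$$
and let $p\in V$ be a unit vector. We may assume that the common value of $\ell_p(u_i)$ is nonpositive. Apply Proposition \ref{prop:T} in case (S) with $t=1/2$. We get $q_\alpha(Tu_i)\le0$ for all $i$, so the sets $\Psi(\omega_i\setminus\{\pm p\})$ form a minimal partition. Lemma \ref{lem:uc} then forces $q_\alpha(Tu_i)=0$ for all $i$. Hence equality holds in Proposition \ref{prop:T}, and each $u_i$ is invariant along $p$.
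\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Statement $(i)$ follows from Proposition \ref{prop:value} and \eqref{eq:chainB}.

Let $(\omega_1,\dots,\omega_m)$ be a minimal partition of $B^N$, with first eigenfunctions $u_i$, and consider case (B). We have $q_\alpha(Tu_i)\le q(u_i)\le0$. Since $\alpha_m(N+1)=\alpha$, the sets $\Psi(\omega_i\setminus\{0\})$ form a minimal partition of $S^N$. By Lemma \ref{lem:uc} they are connected, hence so are the $\omega_i$, and $q_\alpha(Tu_i)=q(u_i)=0$. Therefore $Tu_i$ is a first eigenfunction, and Proposition \ref{prop:T} gives $u_i=\vphi f_i(\theta)$.

Put $U_i(x)=|x|^\alpha f_i(x/|x|)$ on $\R^N$. The homogeneous extension of $Tu_i$ to $\R^N\times\R p$ is $\sqrt c\,U_i(x)$. By Proposition \ref{prop:structure}, these extensions are all invariant along a subspace of codimension at most $m-1$, and they are also invariant along $p$. So, after a rotation of $\R^N$, they depend on $x_1,\dots,x_{m-1}$ only. Since $|u_i|>0$ in $\omega_i$, statement $(ii)$ follows.

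Finally let $m=3$. Among three disjoint open subsets of $S^1$, one has measure at most $2\pi/3$. Hence $\alpha_3(2)=3/2$, which gives the value of $\Leh_3(B^N)$, and the three wedges attain it. For an arbitrary minimal partition, $U_i=r^{3/2}g_i(\vartheta)$ in polar coordinates of the $(x_1,x_2)$-plane. Applying Lemma \ref{lem:rep} once for each removed variable, we obtain
$$
\int_{S^1}(g_i')^2=\frac94\int_{S^1}g_i^2.
$$
Thus each of the three disjoint sets $\{g_i\ne0\}$ contains an arc of length at least $2\pi/3$. They are therefore three equal arcs, which proves $(iii)$.
\end{proof}

\section{Eigenvalues of higher order. Proof of Theorem \ref{thm:main2}}\label{sec:4}

For general $\kk$ the energy has to be controlled on a product of spheres, and not on a single vector. We do this in Gaussian space, where no analysis of minimizers is needed. We use two published results.

\begin{itemize}
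\item (Pr\'ekopa \cite{Pre}) Marginals of log-concave functions are log-concave.
\item (Caffarelli \cite{Caf}) If $W:\R^d\to\R\cup\{+\infty\}$ is convex and $e^{-W}\gamma_d$ is a probability measure, then there is a $1$-Lipschitz map $\Theta:\R^d\to\R^d$ which pushes $\gamma_d$ forward to $e^{-W}\gamma_d$.
\end{itemize}

\begin{prop}\label{prop:gauss}
Let $N\ge K$. Let $\omega_1,\dots,\omega_m\subset\R^N$ be disjoint open sets with $\lambda_{k_i}(\omega_i;\gamma_N)<\Lambda_i$. Then there are disjoint open sets $\omega_i'\subset\R^{K-1}$ such that $\lambda_{k_i}(\omega_i';\gamma_{K-1})<\Lambda_i$ for every $i$.
\end{prop}

\begin{proof}
1. Choose $k_i$-dimensional spaces $E_i\subset C_c^\infty(\omega_i)$ on which the form $\int(|\nabla u|^2-\Lambda_iu^2)\,d\gamma_N$ is negative definite. Let $C_0$ be a closed ball which contains the supports of all their elements. Given bases $(u_{i,a})_a$ of the spaces $E_i$, put
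$$
F_{i,ab}=\nabla u_{i,a}\cdot\nabla u_{i,b}-\Lambda_iu_{i,a}u_{i,b}.
$$
We call a compact convex set $C$ with nonempty interior \emph{balanced} if there is $\eta\ge1$ such that
\begin{equation}\label{eq:balanced}
\frac1{\gamma_N(C)}\int_CF_{i,ab}\,d\gamma_N=-\eta\,\delta_{ab}\qquad\text{for all }i,a,b.
\end{equation}
This means that the mean energies over $C$ of all the components are equal to $-\eta$ at every point of the product of the unit spheres of $E_1,\dots,E_m$. We choose the bases so that $C_0$ is balanced with $\eta=1$.

Let $G:\R^N\to\R^{K-1}$ be the map whose components are the functions $F_{i,ab}$ with $a<b$, and $F_{i,aa}-F_{1,11}$ with $(i,a)\ne(1,1)$. Then \eqref{eq:balanced} is equivalent to
$$
\int_CG\,d\gamma_N=0,\qquad \int_C(F_{1,11}+1)\,d\gamma_N\le0.
$$

2. Let $C$ be balanced, let $L:\R^N\to\R^K$ be linear and onto, and let $y\in\R^K$. For $v\in S^{K-1}$ put $H_v=\{x:\ v\cdot(Lx-y)\ge0\}$. The map
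$$
S^{K-1}\to\R^{K-1},\qquad v\mapsto\int_{C\cap H_v}G\,d\gamma_N,
$$
is continuous, and it is odd because $\int_CG\,d\gamma_N=0$. By the Borsuk--Ulam theorem it vanishes at some pair $\pm v$. One of the two sets $C\cap H_{\pm v}$ has positive measure and a nonpositive integral of $F_{1,11}+1$. This set is balanced.

Enumerate the pairs $(L,y)$ with rational entries and apply this step to each of them in turn. We obtain balanced sets $C_0\supset C_1\supset\cdots$. The convex set $C_\infty=\bigcap_nC_n$ has dimension at most $K-1$. Indeed, otherwise there would be a rational pair $(L,y)$ with $y$ in the interior of $L(C_\infty)$, whereas $C_\infty$ is contained in one of the corresponding half-spaces $H_v$.

3. Let $Z\supset C_\infty$ be an affine subspace of dimension $K-1$, and let $\Pi$ be the orthogonal projection onto $Z$. We identify $Z$ isometrically with $\R^{K-1}$, with origin at $\Pi(0)$. Let $\sigma_n$ be the image under $\Pi$ of the normalized restriction of $\gamma_N$ to $C_n$. By Pr\'ekopa's theorem, $\sigma_n=e^{-W_n}\gamma_{K-1}$ with $W_n$ convex.

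Since $\sup_{x\in C_n}|x-\Pi x|\to0$ and the functions $F_{i,ab}$ are uniformly continuous, \eqref{eq:balanced} implies that, for large $n$,
$$
\int_Z\big(|\nabla u|^2-\Lambda_iu^2\big)\,d\sigma_n<0\qquad\text{for all }i\text{ and all }u\in E_i\setminus\{0\}.
$$
Fix such an $n$, and let $\Theta:\R^{K-1}\to Z$ be a $1$-Lipschitz map which pushes $\gamma_{K-1}$ forward to $\sigma_n$. The open sets $\omega_i'=\Theta^{-1}(\omega_i)$ are disjoint. For $u\in E_i$, the function $u\circ\Theta$ is bounded and Lipschitz, and its support is a closed subset of $\omega_i'$. Hence it belongs to $H^1_0(\omega_i';\gamma_{K-1})$. Since $|\nabla(u\circ\Theta)|\le|\nabla u|\circ\Theta$, we get
$$
\int\big(|\nabla(u\circ\Theta)|^2-\Lambda_i(u\circ\Theta)^2\big)\,d\gamma_{K-1}<0\qquad\text{for all }u\in E_i\setminus\{0\}.
$$
In particular these functions span a space of dimension $k_i$, and the proof is complete.
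\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Taking cylinders over a partition shows that $\Leh_\kk(\gamma_N)$ is nonincreasing in $N$. By Proposition \ref{prop:gauss}, it is therefore equal to $\alpha$ for every $N\ge K-1$. Let $N\ge K$, so that $N-1\ge2$. Applying \eqref{eq:chainG} in dimensions $N$ and $N-1$, we obtain
$$
\alpha=\Leh_\kk(\gamma_N)\le\alpha_\kk(N)\le\Leh_\kk(\gamma_{N-1})=\alpha.
$$
Hence $\alpha_\kk(N)=\alpha_\kk(N+1)=\alpha$, and the two bounds in \eqref{eq:chainB} coincide.
\end{proof}

\subsection{Further extensions}

By \eqref{eq:chainG} and Proposition \ref{prop:value}, we have $\Leh_m(\gamma_N)=\alpha_m(m-1)$ for $m\ge3$ and $N\ge m-1$. The proof of Theorem \ref{thm:main1}$(ii)$ applies with case (G) in place of case (B), and shows that Gaussian minimal partitions are made of cones depending on $m-1$ variables. The same is then true for the harmonic oscillator $-\Delta+|x|^2/4$, whose Dirichlet eigenvalues are the Gaussian ones shifted by $N/2$.

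Proposition \ref{prop:gauss} allows a different level for each cell. Hence the Gaussian infimum of the functional $\sum_i\lambda_{k_i}(\omega_i)$, which is the one considered in \cite{TT}, is also independent of $N\ge K-1$. On the other hand, the transplantation of Section \ref{sec:2} needs a common exponent for all the cells, and we obtain no conical structure for the sum. In particular we do not prove Bishop's conjecture \cite{Bis,HHOT2} that three equal lunes minimize $\sum_i\lambda_1(\omega_i)$ on $S^2$. By taking cones and using Proposition \ref{prop:gauss}, that conjecture would follow, on spheres of every dimension, from the inequality $\sum_{i=1}^3\lambda_1(\omega_i;\gamma_2)\ge9/2$ for partitions of the plane.

Finally, we have not computed $\alpha_m(m-1)$ for $m\ge4$. We conjecture that it is attained by the radial projection onto $S^{m-2}$ of the facets of a regular simplex. For $m=4$ this is the tetrahedral partition proposed in \cite{HHOT2}.

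\end{document}
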